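\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\lb}{\lambda}
\newcommand{\ap}{\alpha}
\newcommand{\vp}{\varphi}
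\newcommand{\ep}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hot}{ht}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}
\title[Standard modules and complete intersections]{Standard modules of affine Lie algebras, monodromy-free opers, and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this paper $\g$ is a complex affine Lie algebra of type $A_r^{(1)}$ $(r\ge1)$, $D_r^{(1)}$ or $E_r^{(1)}$. For a dominant integral weight $\lb$ of positive level, $V_\lb$ is the standard (irreducible integrable) $\g$-module with lowest weight $-\lb$.

Consider first a simple module over a finite-dimensional simple Lie algebra. The Poincar\'e polynomial of its principal grading is the Dynkin polynomial \cite{Dy}. Weyl's formula writes it as a product that looks like the Hilbert series of a complete intersection. While studying Kirillov's family algebras \cite{Ki}, Panyushev \cite{Pa} found a ring behind this polynomial when all weight multiplicities equal one. Such a module is free of rank one over a commutative Gorenstein algebra of operators, which contains the centraliser of a principal nilpotent element. Feigin, Frenkel and Rybnikov \cite{FFR} removed the restriction on multiplicities, and identified the ring with the functions on a scheme of monodromy-free opers. Hausel's big algebras \cite{Ha} are the equivariant form of these rings.

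For affine $\g$ the product formula persists. It is Lepowsky's formula \cite[10.10]{Ka1}
\begin{equation}\label{dyn}
\mathcal D_\lb(q):=\sum_n\dim(V_\lb)_n\,q^n=\prod_{\gamma>0}\Bigl(\frac{1-q^{(\lb+\rho,\gamma)}}{1-q^{(\rho,\gamma)}}\Bigr)^{\dim\g_\gamma}.
\end{equation}
Up to a factor due to the principal Heisenberg subalgebra $\s=\bigoplus\s_j$, these series include the product sides of the Rogers--Ramanujan identities. Lepowsky and Wilson \cite{LW} constructed bases that account for the sum sides. At the end of the introduction to \cite{FFR}, its authors predicted that standard modules are also generated by commuting creation operators, and that the relations are the no-monodromy conditions on affine opers. Their finite-dimensional proof uses the centre at the critical level, a dimension count, and the socle of the ring. None of these is at hand for affine $\g$.

We prove the predicted statement for every $\lb$. Let $e=\sum e_i$, and let $\fc$ be the natural complement to $\prod_{j\ge2}\s_{-j}$ in the completed negative nilradical. Consider the connections
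\[
 -\partial_t+e+\frac{X-\lb}{t},\qquad X\in\fc .
\]
Absence of monodromy imposes $\dim\g_\gamma$ equations of degree $(\lb+\rho,\gamma)$ on $X$ for each positive root $\gamma$. Let $B_\lb$ be the quotient of $\C[\fc]$ by these equations. The main result (Theorem~\ref{main}) is this:

\smallskip\noindent
{\sl The no-monodromy equations form a regular sequence, and $V_\lb$ is a free module of rank one over $B_\lb\otimes\Sym(\bigoplus_{j\ge2}\s_j)$, generated by the lowest weight vector.}
\smallskip

Thus the factors in the denominator of \eqref{dyn} are generators and those in the numerator are relations. In particular, each of the two Rogers--Ramanujan vacuum spaces is a polynomial ring in commuting operators whose degrees are $\equiv\pm1$, respectively $\equiv\pm2\pmod 5$.

Here is the plan of the proof. We let $\lb$ vary, and construct commuting Baxter operators on the generic dual Verma module. They are the values at $\mu=0$ of a polynomial family, $\mu\in\h$, which has the Bethe vectors of the Gaudin model with twist $e+\mu$ as eigenvectors. The Miura transformation turns $X$ into a polynomial in these operators. The Baxter operators have poles at dominant weights, and we show that these cancel in $X$. In the other direction, we show that vectors are polynomials in the oper data outside a set of codimension two in $\lb$. A depth argument and \eqref{dyn} then give freeness and regularity together, one degree at a time.

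Affine Gaudin models and their conjectural spectra were introduced by Feigin and Frenkel \cite{FF}. The periods of affine opers used below are due to Lacroix, Vicedo and Young \cite{LVY}, following \cite{DS}. Our rational functions of Bethe roots are those of \cite{SV} and \cite{FS}, and the Poisson bracket on them is that of the monopole spaces \cite{FKMM}. The idea of viewing a Bethe algebra as the functions on a critical set is in \cite{MTV}. The reflections in Section~3 are the reproduction procedure of Mukhin and Varchenko \cite{MV1,MV2}. Removing poles hyperplane by hyperplane is modelled on \cite{Ka2}. We do not treat the non-simply laced types, and we do not compare our operators with the non-local Hamiltonians proposed in \cite{FF}.

Section~1 contains what we need about opers. In Section~2 we study the Bethe equations, and in Section~3 we construct the operators and examine their poles. Cyclicity is the subject of Section~4. Certain levels require an extra vanishing statement, which is proved in Section~5. The main theorem and its consequences are in Section~6.

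\section{Generalities on affine opers}

We identify the Cartan subalgebra $\h$ with $\h^*$, so that $(\ap_i,\ap_i)=2$, $[e_i,f_i]=\ap_i$, and the null root $\delta$ is central. Let $\omega_i$ be the fundamental weights, $\rho=\sum\omega_i$, and $h=(\rho,\delta)$. The level of $\lb$ is $k=(\lb,\delta)$. The $f_i$ generate $\n$, the $e_i$ generate $\n_+$, and $N$ is the pro-unipotent group of the completion of $\n$. Let $\g=\bigoplus\g_n$ be the principal grading. Elements of $\g_{-n}$ are said to have height $n$.

The subalgebra $\s$ consists of the $x\in[\g,\g]$ with $[e,x]\in\C\delta$. We use the following facts \cite[Ch.\,14]{Ka1}. For $n\ne0$ we have $\g_n=\s_n\oplus\q_n$, where $\q_n$ is the orthogonal of $\s_{-n}$. The map $\ad e:\q_{-n-1}\to\q_{-n}$ is bijective for $n\ge1$. The only non-zero brackets in $\s$ are
\begin{equation}\label{heis}
[p,p']=\tfrac jh\,(p,p')\,\delta\qquad(p\in\s_j,\ p'\in\s_{-j}).
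\end{equation}
The $j>0$ with $\s_j\neq0$ are the {\it exponents}; none is divisible by $h$. By \eqref{heis}, for $u\in\h$ and $p\in\s_j$ the $\s_j$-component of $[u,p]$ is $\frac jh(u,\delta)p$. Put
\[
\fa=\prod_{j\ge2}\s_{-j},\qquad \fa_+=\bigoplus_{j\ge2}\s_j,\qquad \fc=\g_{-1}\oplus\prod_{n\ge2}\q_{-n}.
\]

Let $M=\C[N]$, graded by height. It is the graded dual of the Verma module with highest weight $\lb$, for any $\lb\in\h$; denote the action by $\pi_\lb$. From now on the dominant weight is called $\lb_0$, its level is $k_0>0$, and $\lb$ is a variable. Let $M^{(i)}\subset M$ be the kernel of the $(\lb_0+\rho,\ap_i)$-th power of the right derivative along $f_i$. It is $\pi_\lb$-stable whenever $(\lb-\lb_0,\ap_i)=0$, and $V_{\lb_0}=\bigcap_iM^{(i)}$ \cite[10.4]{Ka1}. Let $R$ be the local ring of $\h$ at $\lb_0$, let $\K$ be its field of fractions, and set $s=k-k_0\in R$.

Gauge transformations act by $y\cdot(-\partial+L)=-\partial+y'y^{-1}+\Ad(y)L$. For an $\h$-valued function $u$, put $\nabla_u=-\partial+e+u$. For $y\in N[[t]]$ write $\log y=\sum_l x_lt^l$. Let $\sum y_i(t)f_i$ be its part of height one, and put $\bar u=\sum y_i(t)\ap_i$. Our basic equation is
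\begin{equation}\label{oper}
y\cdot\nabla_{\bar u-\lb/t}=-\partial+e+\frac{X-\lb}t,\qquad y\in N[[t]],\quad X\in\fc .
\end{equation}
Let $\cO$ be the $R$-algebra generated by the coordinates of $X$ and $y$ subject to \eqref{oper}. It is graded: the root components $X_\gamma$ and $x_{l,\gamma}$ have degrees $\hot\gamma$ and $\hot\gamma+l$. The $\g_{-\gamma}$-component of the coefficient of $t^{l-1}$ in \eqref{oper}, $l\geq0$, has linear part
\begin{equation}\label{lin}
(l-(\lb,\gamma))\,x_{l,\gamma}+[x_{l-1},e]_\gamma-\delta_{l0}X_\gamma .
\end{equation}
Hence $\cO\otimes\K=\K[\fc]$. At $\lb=\lb_0$ we can eliminate the $x_{l,\gamma}$ with $l\ne(\lb_0,\gamma)$. Set the other $x_{l,\gamma}$ equal to zero. There remain $\g_{-\gamma}$-valued equations $P_\gamma(X)=0$ of degree $(\lb_0+\rho,\gamma)$. These are the {\it no-monodromy equations}: the gauge transformation $t^{\lb_0}$ makes $\nabla_{\bar u-\lb_0/t}$ regular at $0$. We put
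\[
B_{\lb_0}=\C[\fc]/(P_\gamma).
\]
It is a quotient of the closed fibre of $\cO$.

We recall the Drinfeld--Sokolov densities \cite{DS}, in the form given in \cite[\S3]{LVY}. The construction works over any differential $\C$-algebra. A connection $-\partial+e+b$, with $b$ in the completion of $\h\oplus\n$, is $N$-gauge equivalent to $-\partial+e+\kappa\rho+\sum H_j$, where $\kappa=(b,\delta)/h$ and $H_j\in\s_{-j}$. One can take $H_j$ to be the $\s_{-j}$-component of $b$ plus a differential polynomial, without constant term, in the components of smaller height. For $\nabla_u$ it is homogeneous of degree $j+1$ in $u$ and $\partial$. For $j\ge2$ it is gauge invariant modulo the image of $\partial+j\kappa$. So the residues of $\exp(j\int\kappa)H_j\,dt$, where this form is single-valued, are gauge invariant.

Call an exponent $j$ {\it resonant\/} if $m_j=jk_0/h$ is an integer. Let $U=\C[y_{i,l}]$ be the polynomial ring in the Taylor coefficients of the $y_i(t)$, with augmentation ideal $U_+$. For $u=\bar u-\lb/t$, let $\tau$ be the regular part of the series $\frac12(u,u)+(\rho,u')$. For resonant $j\ge2$ put
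\[
E_j=\Res_0\,t^{-m_j}H_j(u)\,dt .
\]
The coefficients of $\tau$ and the coordinates of $E_j$ lie in $R\otimes U_+$.

\begin{lem}\label{pres}
The algebra $\cO$ is generated over $R\otimes U$ by $\s_{-j}$-valued variables $K_j$ of degree $j+m_j$, one for each resonant $j\ge2$. The defining relations are $\tau=0$ and $\frac jh sK_j=C_j$, where $C_j$ involves only $U$ and the $K_{j'}$ with $j'<j$. Modulo $s$, $\tau$ and the relations with $j'<j$, we have $C_j=E_j$.
\end{lem}
\begin{proof}
We solve \eqref{oper} by induction on the height $n$. Pair the part of height one with $e$ and use the invariance of the form. This gives $\tau=0$ and
\begin{equation}\label{eX}
(e,X)=-(\lb,\bar u(0)).
\end{equation}
For $n\ge2$, let $\psi$ be the $\s_{-n}$-component of $\log y$. The $\s_{-n}$-component of \eqref{oper} reads $\psi'-\frac{nk}{ht}\psi+A\psi+C=0$, with $A$ and $tC$ regular and already known. This determines $\psi$, except when $n$ is resonant. In that case the coefficient $K_n$ of $t^{m_n}$ stays, and we get the stated relation. Next take the $\q_{-n}$-component of \eqref{oper}. Its polar part determines the $\q_{-n}$-component of $X$, and its regular part determines the $\q_{-n-1}$-component of $\log y$.

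Now work modulo $s$ and the earlier relations. Up to height $j$, the two sides of \eqref{oper} differ only by $C_jt^{m_j-1}$. The density $H_j$ of the right side is a polynomial in $t^{-1}$ without constant term. Gauge invariance of the residue gives $E_j=C_j$.
\end{proof}

We also need $X$ as a function on a larger space. Conjugate by $t^{-\rho}$ and multiply by $t$. Then $\nabla_u$, for $u\in-\lb/t+\h[[t]]$, becomes an element of
\[
\cS_\lb=\Bigl\{-t\partial+e-\lb-\rho+\sum_{n\ge1}t^nb_n\ \Big|\ b_n\in\h\oplus\n\Bigr\}.
\]
Here $\n$ is {\it not\/} completed. The group $\Gamma=\exp(t\,\n[[t]])$ acts on $\cS_\lb$.

\begin{lem}\label{normal}
Suppose that $jk/h\notin\Z_{\ge0}$ for all exponents $j\ge2$, and $(\lb,\gamma)\notin\Z_{<0}$ for all roots $\gamma>0$. Then each $\Gamma$-orbit in $\cS_\lb$ has a unique element with $b_n\in\C\rho+\s_{-1}+(\fc\cap\g_{-n})$ for all $n$.
\end{lem}
\begin{proof}
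The transformation $\exp(t^nx)$ adds $nx+[x,e-\lb-\rho]$ to $b_n$. We must show that this map from $\n$ to $\h\oplus\n$ is bijective modulo the indicated subspace. In heights greater than $n$ it is triangular with non-zero diagonal. In heights at most $n$ the dimensions agree, so we check injectivity. Let $x$ be in the kernel. The Cartan component shows that $x$ has no part of height one. If its lowest part has height $j$, then the component of height $j-1$ shows that this part lies in $\s_{-j}$. The $\s_{-j}$-component shows that it is killed by $n-j-jk/h\ne0$.
\end{proof}

The $(\fc\cap\g_{-n})$-components of the $b_n$ in this normal form define a $\Gamma$-invariant map $X:\cS_\lb\to\fc$. It is polynomial, with coefficients rational in $\lb$. By uniqueness, it agrees with the $X$ of \eqref{oper}. For $b\in\C[\fc]$ we write $b(u)=b(X(\nabla_u))$.

\begin{lem}\label{flat}
If $\fp\subset R$ is a prime of height at most $2$, then each graded component of $\cO_\fp$ is free over $R_\fp$.
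\end{lem}
\begin{proof}
It suffices to show that the fibre at $\fp$ has the Hilbert series of $\C[\fc]$. This is clear if the linear forms \eqref{lin} are independent modulo $\fp$. Assume that they are dependent in degree $n$.

1. A dependence is a non-zero $\xi\in\n_+$, of degree at most $n$, with $[\lb+\rho-e,\xi]=n\xi$. Its top component commutes with $e$, so it lies in some $\s_j$. The $\s_j$-component of the equation gives $n=j+jk/h$. Hence $j$ is resonant and $s\in\fp$.

2. The completed group of $\n_+$ conjugates $\lb+\rho-e$ to $\lb+\rho$. It takes $\xi$ to an element $x$ in the sum of the $\g_\gamma$ with $(\lb+\rho,\gamma)\equiv n$ modulo $\fp$. As $\fp$ has height at most $2$, these roots have proportional finite parts. No two of them differ by a root, because $\lb_0+\rho$ is regular. So they form a set $\{a\delta\}$, $\{\ap+a\delta\}$ or $\{\ap+a\delta,-\ap+a'\delta\}$. Put $c=a$ in the first two cases and $c=(a+a')/2$ in the third.

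Pass to the loop algebra, with loop variable $\zeta$. Let $\bar x$ and $\bar p$ be the values at $\zeta=1$ of $x$ and of the top component of $\xi$. For a homogeneous invariant polynomial $J$ we have $J(\xi)=J(\bar x)\zeta^{c\deg J}$, and the coefficient of $\zeta^{j\deg J/h}$ in $J(\xi)$ is $J(\bar p)$. Since $\bar p$ is semisimple and non-zero, we get $c=j/h$ and $J(\bar p)=J(\bar x)$ for all $J$. As $h\nmid j$, we are in the third case, $j\equiv h/2\pmod h$, and $\bar p$ is conjugate to a multiple of $\ap$. By Kostant \cite{Ko}, the centraliser of $e|_{\zeta=1}$ is a Cartan subalgebra on which the principal automorphism of order $h$ acts as a Coxeter element, and all its orbits on roots have $h$ elements. Here it sends a root to its negative. Hence $h=2$. Moreover, $k_0+2$ divides $2(\lb_0+\rho,\ap)$. So $\g$ has type $A_1^{(1)}$, and $\fp$ is the locus $\lb\in(a-1)\rho+\C\delta$ for an integer $a\ge2$.

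3. In this last case we use Lemma~\ref{pres}. Write $\bar u\equiv\sum_{n\ge1}u_nt^{n-1}\ap_1$ modulo $\delta$. Each coefficient of $\tau$ of degree different from $a$ eliminates a coefficient of the $\delta$-component of $\bar u$. Denote the coefficient of degree $a$ by $E_1$. It remains to show that $E_1,E_3,E_5,\dots$ is a regular sequence in $\C[u_1,u_2,\dots]$. Apply the gauge transformation $t^\lb$ and take $t^a/a$ as coordinate. Then $E_j$ becomes the residue of the usual $j$-th mKdV density of the field $f=\sum u_nt^{n-a}$. Modulo total derivatives, this density is even in $f$, and its quadratic part is a non-zero multiple of $(f^{((j-1)/2)})^2$. So $E_j$ has degree $aj$ and contains $u_{\lfloor aj/2\rfloor}u_{\lceil aj/2\rceil}$. Order the monomials of a given degree by preferring a smaller exponent of $u_1$, then of $u_2$, and so on. The monomials just found are the leading ones, and they are pairwise coprime.
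\end{proof}

\section{The Bethe equations and Poisson homology}

A {\it configuration\/} is a finite set $S$ with a simple root $\ap_a$ (the colour) and a point $w_a\in\C$ for each $a\in S$. Its weight is $\beta=\sum\ap_a$. Let $f_a$ be the generator of colour $\ap_a$, and let $\ep_a$ be commuting variables with $\ep_a^2=0$. For distinct $w_a$ there is a unique $N$-valued rational function $Y(t)$, regular away from the $w_a$, such that $Y(\infty)=1$ and $Y\exp(-\ep_af_a/(t-w_a))$ is regular at $w_a$ for each $a$. It is obtained by adding one point at a time:
\begin{equation}\label{rec}
\ep_a\partial_aY\cdot Y^{-1}=\frac{A_a}{t-w_a},\qquad A_a=\ep_a\Ad(Y(w_a))f_a,\qquad\partial_a=\partial/\partial\ep_a .
\end{equation}
Define a Poisson bracket and, for a rational $\h$-valued function $g$, a derivation:
\[
\{\psi,\vp\}=\sum_{a\ne c}\frac{(\ap_a,\ap_c)}{w_a-w_c}(\ep_a\partial_a\psi)(\ep_c\partial_c\vp),\qquad D_g=\sum_a(\ap_a,g(w_a))\,\ep_a\partial_a .
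\]
The $D_g$ commute and preserve the bracket.

For $z\in\C$ let $F_z=\C[N[[t-z]]]$, and let $M_z\simeq M$ be the subalgebra of functions of the value at $z$. Let $F_\infty$ be the algebra of functions on the elements of $N[[t^{-1}]]$ equal to $1$ at $\infty$. Fix finitely many {\it marked\/} points, and let $\vp$ lie in the tensor product of their algebras. Evaluate $\vp$ on the expansions of $Y$, and let $\vp_S$ be the coefficient of $\prod\ep_a$. It is a rational function of the $w_a$, symmetric in each colour. By \eqref{rec} its poles on the diagonals are simple. The derivation $D_g$ multiplies it by $\sum_a(\ap_a,g(w_a))$.

For a one-form $\omega=\vp\,d\psi$ put $\omega_a=\vp\,\ep_a\partial_a\psi$. For a rational $\n_+$-valued function $\eta$, let $\theta_\eta=\sum_a\Res_{w_a}(\eta,dY\,Y^{-1})dt$; then $(\theta_\eta)_a=(\eta(w_a),A_a)$. By the residue theorem, the $\theta_\eta$ with $\eta\in(t-z)^{-1}\n_+[(t-z)^{-1}]$ are the right invariant forms of $F_z$. Those with $\eta\in\n_+[t]$ are the right invariant forms of $F_\infty$. Let $\xi_\eta$ be the vector field that the bracket attaches to $\theta_\eta$. We multiply forms by scalar functions $g(t)$ according to $g\cdot\theta_\eta=\theta_{g\eta}$. Finally, $\Pi$ denotes the sum of the principal parts at the $w_a$.

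\begin{lem}\label{pois}
{\sf (i)} A function $\vp$ is determined by the $\vp_S$.

{\sf (ii)} Write $Z=\Ad(Y^{-1})\eta=Z_-+Z_\h+Z_+$. Then
\begin{equation}\label{vf}
D_gY\cdot Y^{-1}=\Pi(\Ad(Y)g),\qquad \xi_\eta Y\cdot Y^{-1}=-\Ad(Y)\Pi(Z_\h)-\Pi(\Ad(Y)Z_+).
\end{equation}

{\sf (iii)} If $\infty$ is not marked, simultaneous left translation by $N$ preserves the bracket and commutes with $D_g$ whenever $g(\infty)=0$.
\end{lem}
\begin{proof}
(i) The functions vanishing on every $Y$ form a proper ideal. By \eqref{rec} it is stable under the vector fields $\Ad(Y(w))f_i/(t-w)$. Multiply by a power of the local coordinate at a marked point, and take the residue in $w$ there. At a finite point $z$ we get the right translations by $f_i(t-z)^l$, $l\ge0$. At $\infty$ we get the right translations by $f_it^{-l}$, $l\ge1$. For $l=0$ we get conjugation by $f_i$ at $\infty$, combined with left translation at the other points. The brackets of these fields include all right translations, so the ideal is zero.

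(ii) The residue of $\Ad(Y)g$ at $w_a$ is $(\ap_a,g(w_a))A_a$. This gives the first formula. Put $\eta_a=(\theta_\eta)_a$. The first formula, applied to $g=\ap_a/(t-w_a)$, yields
\[
\xi_\eta Y\cdot Y^{-1}=-\sum_a\eta_a\frac{\Ad(Y(t))\ap_a-\Ad(Y(w_a))\ap_a}{t-w_a}.
\]
From the local form of $Y$ at $w_a$, the residue of $Z_\h$ is $\eta_a\ap_a$ and that of $\Ad(Y)Z_+$ is $-\eta_a\Ad(Y(w_a))\ap_a$.

(iii) As $w_a\to\infty$, adding the point $a$ multiplies $Y$ on the left by $1-\ep_af_a/w_a+O(w_a^{-2})$. The terms with index $a$ in the bracket and in $D_g$ are $O(w_a^{-2})$.
\end{proof}

The operator $\Pi$ can be computed by subtracting the principal parts at the marked points and the polynomial part at $\infty$. So \eqref{vf} shows that the algebras $F_z$, $F_\infty$ and their tensor products are Poisson algebras. They are stable under $D_g$ if the poles of $g$ are marked.

Let $v$ be a rational $\h$-valued function, the {\it external field}. The Bethe equations are
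\[
\Phi_a:=(\ap_a,v(w_a))+\sum_{c\ne a}\frac{(\ap_a,\ap_c)}{w_a-w_c}=0 .
\]
Put $u=v+\sum\ap_a/(t-w_a)$. We have
\begin{equation}\label{ricc}
\exp(xf_i)\cdot\nabla_u=\nabla_{u-x\ap_i}+\bigl(x'-x^2+(\ap_i,u)x\bigr)f_i .
\end{equation}
With $x=1/(t-w_a)$, this shows that $\nabla_u$ is gauge equivalent to a connection regular at $w_a$ if $\Phi_a=0$. Also, $\frac12(u,u)+(\rho,u')$ has a simple pole at $w_a$ with residue $\Phi_a$.

Set $b_\psi\vp=\partial_v(\vp\,d\psi)=\vp D_v\psi+\{\psi,\vp\}$. By antisymmetry of the coefficients of the bracket,
\begin{equation}\label{vir}
(\partial_v\omega)_S=\sum_a(\omega_a)_S\,\Phi_a,\qquad\text{in particular}\qquad \bigl(\partial_v(g\cdot d\vp)\bigr)_S=\vp_S\sum_ag(w_a)\Phi_a .
\end{equation}
We call the elements $\partial_v\omega$ {\it relations}. Note that
\begin{equation}\label{comm}
[b_\psi,b_{\psi'}]=b_{\{\psi,\psi'\}},\qquad[D_g,b_\psi]=b_{D_g\psi}.
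\end{equation}

\begin{lem}\label{glin}
Let $F$ be $F_\infty$, or $F_z$ with $z\ne0$. Suppose that $\theta_\eta\in\Omega^1(F)$, and that $g$ and $v+\lb/t$ have poles only at the point of $F$. Then $D_g$ and $\vp\mapsto\partial_v(\vp\theta_\eta)$ act on $M_0\otimes F$ as locally finite sums $1\otimes D+\sum\pi_\lb(x)\otimes a_x$, with $x\in\g$ and $a_x\in F$. If $z$ is finite and $g$, $\eta$ have simple poles there, then $a_x\in M_z$.
\end{lem}
\begin{proof}
Up to sign, $\pi_\lb(x)$ is the vector field $\Ad(Y)(\Ad(Y^{-1})x)_-$ plus the function $(x,\Ad(Y)\lb)$, where $Y=Y(0)$. By \eqref{vf}, the value of $\xi_\eta Y\cdot Y^{-1}$ at $0$ is
\[
\Ad(Y)Z_--\eta(0)+\Ad(Y)x'+x''.
\]
Here $x'\in\h$ and $x''$ come from the principal parts at the other point, so they have coefficients in $F$. Since the sum lies in the completed $\n$, it is the vector field of $\eta(0)-x'$ plus that of an element of the completed $\n$. Further, $\partial_v(\vp\theta_\eta)=\xi_\eta\vp+\vp\,\partial_v\theta_\eta$, and $\partial_v\theta_\eta\in(\eta(0),\Ad(Y)\lb)+F$ by the residue theorem. The case of $D_g$ is the same, with $\Ad(Y)g(0)$ in place of the first three terms.
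\end{proof}

Now let $v=-\sum_z\lb_z/(t-z)+v_1$, where $z$ runs over the finite marked points. Let $v_1$ be a polynomial of degree $n$ whose leading coefficient $\mu$ is regular. Put
\[
L=\bigotimes_zM_z\otimes F_\infty,\qquad \cN(v)=L/\partial_v(L\,dF_\infty)=\bigoplus_\beta\cN_\beta(v).
\]
Let $\Conf_\beta$ be the affine space of unordered configurations of weight $\beta$. The $D_g$ with polynomial $g$ make $\cN_\beta(v)$ a $\C[\Conf_\beta]$-module. In weight $\beta$, regularity of $\mu$ is needed only with respect to the roots $\gamma\le\beta$.

\begin{prop}\label{pbw}
Over the ring of functions of the parameters $\lb_z$ and $v_1$, the module $\cN(v)$ is free. The monomials in the coordinates of the $Y(z)$ and of the first $n$ coefficients of $\log Y$ at $\infty$ form a basis. In particular $\cN(\mu-\lb/t)=M$, and every $\pi_\lb$-submodule of $M$ is stable under the algebras $\C[\Conf_\beta]$.
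\end{prop}
\begin{proof}
The map $\partial_v$ is the last differential in the Poisson homology complex $L\otimes_{F_\infty}\Omega^\bullet(F_\infty)$ \cite{Hu}. That is,
\[
\partial(\vp\,d\psi_1\cdots d\psi_p)=\sum_i\pm\,b_{\psi_i}\vp\prod_{l\ne i}d\psi_l+\sum_{i<j}\pm\,\vp\,d\{\psi_i,\psi_j\}\prod_{l\ne i,j}d\psi_l .
\]
Give size $l$ to the coefficient of $t^{-l}$ in $\log Y$, size $l+n$ to its differential, and size $0$ to the $M_z$. By \eqref{vf}, brackets lower the size. So the associated graded differential is contraction with $D_{\mu t^n}$. It takes $\theta_{xt^{l-1}}$ to the coefficient of $t^{-l-n}$ in $(x,\Ad(Y)\mu)$. As $\mu$ is regular, these functions together with the listed coordinates form a coordinate system. Hence the graded complex is a Koszul resolution, and the first claim follows.

Let $M'\subset M$ be a submodule. By Lemma~\ref{glin}, $M'\otimes F_\infty$ is stable under the $D_g$ and the $b_\psi$. Reduction by size takes its elements into $M'$.
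\end{proof}

A point $\bx\in\Conf_\beta$ consists of {\it clusters}, that is, of distinct points $x_1,\dots,x_p$ with weights $\gamma_1,\dots,\gamma_p$. It is {\it non-degenerate\/} if each $\gamma_i$ is a simple root and no $x_i$ is marked. Put
\[
c_\gamma(\lb)=\tfrac12(\gamma,\gamma)-(\lb+\rho,\gamma).
\]
If $\bx$ is in the support of $\cN_\beta(v)$ and has a cluster of weight $\gamma$ at the marked point $z$, then
\begin{equation}\label{kk}
c_\gamma(\lb_z)=0 .
\end{equation}
To see this, use \eqref{vir} with a polynomial $g$ that vanishes at the marked points, has $g'(z)=1$, and vanishes doubly at the other clusters.

Near $\bx$, all $\vp_S$ and $(\omega_a)_S$ lie in one finite $\C[\Conf_\beta]$-module, namely the functions with simple poles along $w_a=w_c$ and $w_a=z$. By the Artin--Rees lemma, completing at $\bx$ amounts to taking closures there. Hence the completion $\cN_\bx(v)$, modulo any power of the maximal ideal, depends only on a finite jet of $v_1$ at the $x_i$. So it is defined for any $v_1$ holomorphic near the $x_i$.

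\begin{lem}\label{loc}
Suppose that no $x_i$ is marked.

{\sf (i)} The completed spaces of functions and of one-forms at $\bx$ are the same for $F_\infty$, for each $F_z$, and for their tensor product.

{\sf (ii)} The completed space of functions is the completed tensor product of those of the clusters. A form of one cluster times functions of the others is a form.
\end{lem}
\begin{proof}
Each of the algebras is generated by the functions $\sum_a\Res_{w_a}(\eta,\log Y)dt$, and in each case the allowed $\eta$ are dense in $\bigoplus_i\n_+[[t-x_i]]$. So the completion is always the closed span of the monomials in the polar Laurent coefficients of $\log Y$ on small circles about the $x_i$. This proves (i).

Let $Y_i$ be the function attached to the $i$-th cluster alone. Then $Y=G_iY_i$ with $G_i$ regular near $x_i$. Solve for the $G_i$ by induction on height. The polar coefficients of $\log Y$ at $x_i$ and those of $\log Y_i$ then differ by series of products of coefficients of smaller height. These series converge in the completion. Such a change of variables is invertible and preserves both closed spans. This proves (ii).
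\end{proof}

\begin{lem}\label{cluster}
Let $\bx$ be a single unmarked cluster of weight $\gamma$, with $\hot\gamma\ge2$. The jets $v$ with $\cN_\bx(v)\ne0$ form a closed set of codimension at least $2$.
\end{lem}
\begin{proof}
Place the cluster at the origin and use $F_\infty$. The set is closed, since it is defined by a rank condition on the fibre at $\bx$. Apply \eqref{vir} with $g=1$ and $g=t$. It shows that the set lies in the hyperplane $(\gamma,v(0))=0$, and that it is empty unless $(\gamma,\gamma)=2\hot\gamma$. In that case $\gamma$ is not a multiple of a simple root, and $(\gamma,\ap_i)>0$ for some $i$. Take a constant $v=\mu$ with $(\gamma,\mu)=0$ and $(\ap_i,\mu)=1$. It is enough to show that a functional $\ell$ which kills the relations and the maximal ideal is zero.

Write $Y=Y'\exp(y_if_i)$, where $\log Y'$ has no $f_i$-component and $y_i=\sum_{l\geq0}\sigma_lt^{-l-1}$. Then $F_\infty=F'[\sigma_0,\sigma_1,\dots]$, where $F'$ consists of the functions of $Y'$. For $a$ of colour $\ap_i$,
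\[
\ep_a\partial_aY'\cdot Y'^{-1}=\ep_a\,\frac{\Ad(Y(w_a))f_i-\Ad(Y(t))f_i}{t-w_a}.
\]
Expand this at $t=\infty$. We see that $F'$ consists exactly of the $\vp$ for which $\vp_S\to0$ as such a $w_a\to\infty$. On $F'$ the limit of $w_a\vp_S$ is $(\mathbf f\vp)_{S\setminus a}$, where $\mathbf f$ is, up to sign, infinitesimal conjugation of $Y'$ by $f_i$. By \eqref{vf} with $\eta=e_i$, the operator $\mathbf e=\{\sigma_0,\cdot\}$ acts on $F'$ as infinitesimal conjugation by $e_i$. This $\mathfrak{sl}_2$-action is locally finite. Since $(\gamma,\ap_i)>0$, the operator $\mathbf{ef}$ is invertible on $F'_\gamma$.

Grade by the degree of $\vp_S$ in the $w_a$. This degree is bounded below, and $\ell$ vanishes in large degrees. Let $p$ be the sum of the $w_a$ of colour $\ap_i$. For homogeneous $\vp\in F'_\gamma$, the element $\vp'=p\vp-\sigma_0\mathbf f\vp$ lies in $F'_\gamma$ by the criterion above. Since $b_{\sigma_0}=\sigma_0+\mathbf e$, we get $\ell(\mathbf{ef}\vp)=\ell(\vp')$. Now $\mathbf{ef}$ preserves the degree, while $\deg\vp'=\deg\vp+1$. By descending induction, $\ell$ kills $F'_\gamma$. Finally, $\ell(\sigma_l\vp)=-\ell(\{\sigma_l,\vp\})$, and the bracket has smaller degree than the product. By ascending induction, $\ell=0$.
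\end{proof}

The next proposition allows us to check operator identities on honest Bethe solutions.

\begin{prop}\label{van}
Let $v=-\lb/t+v_1$, where $v_1$ is holomorphic near a finite union $\Delta$ of disjoint closed discs whose interiors contain $\bx$. Let $G$ be holomorphic near $(\bx,\lb,v_1)$, the last argument ranging over bounded holomorphic functions on the interior of $\Delta$. If $G$ vanishes at all non-degenerate solutions of the Bethe equations, then $G(\cdot,\lb,v_1)$ kills $\cN_\bx(v)$.
\end{prop}
\begin{proof}
Work modulo a power of the maximal ideal. We can approximate $v_1$ on $\Delta$ by polynomials with the same jets at the $x_i$, of large degree $n$, and with regular leading coefficient. So it is enough to treat the family of Proposition~\ref{pbw} for large $n$. It is finite and free over the parameters. Hence it has no embedded components, and each component of its support dominates the parameter space.

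By \eqref{kk}, a generic point of a component has no cluster at $0$. Consider the configurations with $p$ unmarked clusters, one of which has height at least $2$. By Lemma~\ref{loc}(ii), such a configuration is in the support only if each cluster is so for the field produced by $v$ and the other clusters. By Lemma~\ref{cluster} this imposes at least $p+1$ conditions on $v_1$. These configurations depend on $p$ parameters, so they do not dominate. Thus non-degenerate points are dense in the support. At such a point the module is the local ring of the scheme $\{\Phi_a=0\}$. This scheme is smooth, because the equations are independent and affine-linear in $v_1$. Therefore $G$ acts by zero.
\end{proof}

\section{Baxter operators and their poles}

Let $v=\mu-\lb/t$, with $\lb$ and $\mu$ variable, and let $\chi=\sum\ep_a$. Then $d\chi=\theta_e$. By \eqref{vf}, $\{\psi,\chi\}=\Xi\psi$ for the vector field
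\[
\Xi Y\cdot Y^{-1}=\Ad(Y)(e+\bar u)-e ,
\]
where $\bar u$ is formed from $Y$ as it was from $y$. So we can define
\[
\cM=F_0[\lb,\mu]e^\chi\big/\partial_v\bigl(\Omega^1(F_0)[\lb,\mu]e^\chi\bigr).
\]
Omitting the factor $e^\chi$, the relations are $\vp\,\Xi\psi+b_\psi\vp$ with $\vp,\psi\in F_0$. The algebra $F_0$ is graded by height, and also by degree as in Section~1. The relations are homogeneous for the degree if $\deg\mu=1$.

Let $y_{i,l}\in U$ act on $F_0e^\chi$ as $D_{i,l}=D_{-\omega_it^{-l-1}}$. By \eqref{comm}, this makes $\cM$ a $U$-module. On the functions $(\vp e^\chi)_S$, the series $y_i(t)$ acts as multiplication by $Q_i'/Q_i$, where $Q_i=\prod_{\ap_a=\ap_i}(t-w_a)$. We call these the {\it Baxter operators}.

\begin{prop}\label{generic}
After inverting the $c_\gamma(\lb)$ for all non-zero sums $\gamma$ of simple roots, $M[\lb,\mu]\to\cM$ is an isomorphism. For regular $\mu$, the map
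\[
M\to\prod_\beta\cN_\beta(\mu-\lb/t)=\prod_\beta M_\beta,\qquad\vp\mapsto\vp e^\chi,
\]
is unitriangular and polynomial in $\lb$. It is $U$-linear when no $c_\gamma(\lb)$ vanishes.
\end{prop}
\begin{proof}
1. We prove surjectivity. By Nakayama's lemma we may take $\mu=0$. The term $\vp\,\Xi\psi$ has greater height than $b_\psi\vp$, and the height is bounded in each degree. So we may also omit $\chi$. We have $F_0=M\otimes F_0^N$. Let $\vp\in F_0^N$ have weight $\gamma\ne0$. Then $d\vp$ involves only the $\theta_\eta$ with $\eta=O(t^{-2})$. Hence $\omega=t\cdot d\vp$ is an invariant element of $\Omega^1(F_0)$, and $\partial_v\omega=c_\gamma(\lb)\vp$ by \eqref{vir}. Let $\psi\in M$ have height $n$. By Lemma~\ref{pois}(iii), $\partial_v(\psi\omega)-c_\gamma(\lb)\psi\vp$ is killed by every product of $n$ generators $f_i$. So it lies in $M_{<n}\otimes F_0^N$. Induction on $n$ shows that $\psi\vp$ is congruent to an element of $M$.

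2. The map $\vp\mapsto\vp e^\chi$ is unitriangular, and it is polynomial in $\lb$ by Proposition~\ref{pbw}. If no $c_\gamma(\lb)$ vanishes, then $\cN_\beta$ has no cluster at $0$. By Lemma~\ref{loc}(i), the map then factors through a $U$-linear map on $\cM$. This proves injectivity.
\end{proof}

So $U$ acts on $M[\mu]$, with poles only on the hyperplanes $c_\gamma=0$. For $b\in\C[\fc]$ we get the operator $b(u)$, where $u=\mu-\lb/t+\bar u$. We now show that $b(u)$ stays regular when Bethe roots run into $0$. By an {\it invariant function\/} at $\lb_1$ we mean a $\Gamma$-invariant polynomial function on $\cS_\lb$ that depends on finitely many $b_n$, and whose coefficients are rational in $\lb$ and regular at $\lb_1$.

\begin{lem}\label{back}
Let $(\gamma,\gamma)>0$, and let $\lb_1$ be a very general point of the hyperplane $c_\gamma=0$. Let $b$ be an invariant function at $\lb_1$, and let $v_1^0$ be holomorphic near $0$. Then there is a holomorphic function of $(Q,\lb,v_1)$, defined near $Q_i=t^{(\gamma,\omega_i)}$, $\lb=\lb_1$, $v_1=v_1^0$, that equals $b(\nabla_u)$ at all non-degenerate solutions. Here $u=-\lb/t+v_1+\sum\ap_iQ_i'/Q_i$.
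\end{lem}
\begin{proof}
1. Suppose that $\gamma=n\ap_i$. By \eqref{ricc} with $x=Q_i'/Q_i$, the connection $\nabla_u$ is $\Gamma$-equivalent to $\nabla_v+Q_i^{-1}(Q_i''+(\ap_i,v)Q_i')f_i$. The Bethe equations say that $Q_i$ divides $t(Q_i''+(\ap_i,v)Q_i')$. Replace the quotient by the Weierstrass quotient. This gives a holomorphic family in $\cS_\lb$, to which we apply $b$.

2. Otherwise choose $i$ with $(\gamma,\ap_i)>0$, and use induction on $\hot\gamma$. Put $c=(\lb,\ap_i)$. It is not an integer near $\lb_1$. Let
\[
W=\exp\Bigl(-\int(\ap_i,u)\Bigr)=t^c\,e^{-\int_0^t(\ap_i,v_1)}\prod_jQ_j^{-(\ap_i,\ap_j)}.
\]
On a fixed small circle, $W$ has a unique primitive $t^{c+1}\Theta$ with $\Theta$ single-valued. It depends holomorphically on all the data. At the base point, $Q_i\Theta$ is a unit times $t^{(r_i\gamma,\omega_i)}$, where $r_i$ is the simple reflection. At a non-degenerate solution $W$ has no residues, so $Q_i\Theta$ is holomorphic in the disc. If $(r_i\gamma,\omega_i)<0$, there are therefore no such solutions nearby, and there is nothing to prove. Otherwise apply Weierstrass preparation to the regular part of $Q_i\Theta$. Take the resulting polynomial as the new $Q_i$, add $\ap_i$ times the logarithmic derivative of the unit to $v_1$, and replace $\lb$ by $\tilde\lb=\lb-(c+1)\ap_i$. This is a holomorphic map to the corresponding space for $r_i\gamma$, and $c_{r_i\gamma}(\tilde\lb)=c_\gamma(\lb)$.

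At a non-degenerate solution the new field is $\tilde u=u-x\ap_i$, with $x=-W/(t^{c+1}\Theta)$. By \eqref{ricc}, $\nabla_{\tilde u}=\exp(xf_i)\cdot\nabla_u$. On $\cS_\lb$ this gauge transformation is the product of an element of $\Gamma$ and the constant $\exp(-(c+1)f_i)$. The constant maps $\cS_\lb$ onto $\cS_{\tilde\lb}$ and normalises $\Gamma$. So $b(\nabla_u)=\tilde b(\nabla_{\tilde u})$ for an invariant function $\tilde b$.

3. Suppose that $\Theta$ does not vanish at the points of the other colours. Then the new configuration is non-degenerate. It solves the Bethe equations: the new $W$ is the derivative of $-1/(t^{c+1}\Theta)$, and $x$ vanishes at the points of colours adjacent to $\ap_i$. So the induction hypothesis gives the desired equality at such solutions. They are dense among the non-degenerate ones. Indeed, choose a polynomial $\Theta_1$, non-zero at the $w_a$, such that $(t^{c+1}\Theta_1)'$ vanishes to high order at all $w_a$. Adding a small multiple of this derivative to $W$ amounts to a small change of $v_1$ in the direction $\omega_i$. This preserves the Bethe equations and adds a multiple of $\Theta_1$ to $\Theta$. The lemma follows by continuity.
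\end{proof}

\begin{prop}\label{regular}
For $b\in\C[\fc]$, the operator $b(u)$ on $M[\mu]$ has no pole along any hyperplane $c_\gamma=0$ through $\lb_0$. On the hyperplane $(\lb-\lb_0,\ap_i)=0$ it preserves $M^{(i)}[\mu]$.
\end{prop}
\begin{proof}
We have $(\gamma,\gamma)=2(\lb_0+\rho,\gamma)>0$. A very general point $\lb_1$ of the hyperplane satisfies the hypotheses of Lemma~\ref{normal} and lies on no other hyperplane $c_{\gamma'}=0$. Fix a regular $\mu$. By Proposition~\ref{generic} it suffices to consider $\cN_\beta(\mu-\lb/t)$ near $\lb_1$. Let $\bx$ be a point of its support at $\lb_1$. If $\bx$ has no cluster at $0$, then $b(u)$ is a holomorphic function near $\bx$. Otherwise the cluster at $0$ has weight $\gamma$, by \eqref{kk}. Absorb the other clusters into $v_1$, and let $G$ be the function from Lemma~\ref{back}. It defines an operator holomorphic at $\lb_1$. For general $\lb$ nearby this operator equals $b(u)$, by Proposition~\ref{van}.

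Thus at $\lb_1$ the operator $b(u)$ acts on $\cN_\beta$ through $\C[\Conf_\beta]$. The hyperplane $(\lb-\lb_0,\ap_i)=0$ corresponds to $\gamma=(\lb_0+\rho,\ap_i)\ap_i$. There $b(u)$ preserves $M^{(i)}_\beta\subset\cN_\beta$, by Proposition~\ref{pbw}. The proof of that proposition also shows that $\vp\mapsto\vp e^\chi$ maps $M^{(i)}$ into $\prod M^{(i)}_\beta$. By unitriangularity, $M^{(i)}$ is the full preimage.
\end{proof}

\section{Cyclicity}

From now on $\cM$ is taken at $\mu=0$ and over $R$.

\begin{lem}\label{act}
The algebra $U\otimes\Sym(\fa_+)$ acts on $\cM$, with $\fa_+$ acting on $M$ by $\pi_\lb$. The series $\tau$ acts by zero. On $M\otimes\K$, the operators of $U$ commute with $\pi_\lb(\fa)$, and $(e,X)$ acts as $\pi_\lb(e)$.
\end{lem}
\begin{proof}
Let $p\in\s_j$, $j\ge1$. Then $\theta_p=d\psi_p$, where $\psi_p$ is the coefficient of $t^{-1}$ in $(p,\log Y)$ at $\infty$. By \eqref{vf}, $\xi_pY\cdot Y^{-1}=\Ad(Y)Z_-$. Hence $\{\psi_p,F_0\}\subset F_0$, and the $\psi_p$ commute with each other and with $\chi=\psi_e$. Moreover, $D_g\psi_p=-\Res_0(p,\Ad(Y)g)dt\in F_0$ for $g\in t^{-1}\h[t^{-1}]$. By \eqref{comm}, the operators
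\[
T_p=b_{\psi_p}=\xi_p+(p,\Ad(Y(0))\lb)
\]
act on $\cM$ and commute there with each other and with $U$. On $M$ we have $T_p=-\pi_\lb(p)$.

The coefficients of $\tau$ act by $-\sum_aw_a^{-l}\Phi_a$, $l\geq1$. This is zero on $\cM$ by \eqref{vir}, since $t^{-l}\cdot d(\vp e^\chi)\in\Omega^1(F_0)e^\chi$. For $l=0$, the same formula gives $T_e=\sum\Phi_a=(\lb,\bar u(0))$; now use \eqref{eX}. Finally, left translation by $\exp\fa$ preserves $\Xi$ and the functions $y_{i,l}$. So Lemma~\ref{pois}(iii) shows that it acts on $\cM$ and commutes with $U$.
\end{proof}

Let $\nu_d$ be the number of monomials of degree $d$ in the coordinates of the $K_j$.

\begin{prop}\label{cyc}
Let $\bar\cM=\cM/(U_+,\fa_+)\cM$. For $d>0$, the module $\bar\cM_d$ has a filtration with at most $\nu_d$ quotients, each cyclic and killed by $s$.
\end{prop}
\begin{proof}
Filter $\bar\cM$ increasingly by height. We find elements of $R\otimes F_0$ that vanish in the associated graded module. Write $\log Y=\sum x_lt^l$. Let $\fm\subset F_0$ be the ideal of the identity, and $I\subset\fm$ the ideal of $\exp(\fa[[t]])$.

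1. The images of the operators $\Xi\psi+b_\psi$ (for coordinates $\psi$) and $y_{i,l}+D_{i,l}$ vanish in $\bar\cM$. Denote all these operators by $L_\iota=\sigma_\iota+\xi_\iota+a_\iota$. Here $\sigma_\iota$ is the function $\Xi\psi$ or $y_{i,l}$, while the vector field $\xi_\iota$ and the function $a_\iota$ have height one less. The $\sigma_\iota$ lie in $I$. Their linear parts are the coordinates of $[x_l,e]$, and these cut out $\fa[[t]]$. So the $\sigma_\iota$ generate $I$, and $I$ vanishes in the graded module.

2. Let $p\in\s_j$, $j\ge2$, and let $\eta=pt^{-l}$, $l\ge0$. At a point of $\exp(\fa[[t]])$ we have $\Ad(Y^{\mp1})\eta=\eta\pm c(t)\delta$. By \eqref{vf}, $\xi_\eta$ vanishes there. For $l=0$, the operator $T_p$ now shows that all multiples of $q_{p,0}=-(p,\Ad(Y(0))\lb)$ vanish in the graded module.

For $l\ge1$ put $\psi=(p,x_{l-1})$. Since $[p,\fa]$ is central, $d\psi\equiv-\theta_\eta$ modulo $I$. Hence $\{\psi,F_0\}\subset I$. As $\Xi$ vanishes on $\exp(\fa[[t]])$, we also have $\Xi\psi\equiv\Res_0(\eta,\Ad(Y)(e+\bar u))dt$ modulo $I^2$. Put $Y=A\exp x$ with $A\in\exp(\fa[[t]])$. To first order in $x$, the pairing is $(\eta+c\delta,\,e+[x,e]_-)=0$. So $\Xi\psi\in I^2$, and we can write $\Xi\psi=\sum\sigma_\iota g_\iota$ with homogeneous $g_\iota\in I$. For homogeneous $\vp$, the element
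\[
(\Xi\psi+b_\psi)\vp-\sum L_\iota(g_\iota\vp)
\]
vanishes in $\bar\cM$. It is homogeneous for the height. Modulo $I$ it equals $q_{p,l}\,\vp$, where $q_{p,l}=D_v\psi-\sum\xi_\iota(g_\iota)$. So all multiples of $q_{p,l}$ vanish in the graded module.

3. We compute the linear part of $q_{p,l}$. For $x=\log Y$ one has
\[
\Xi x\equiv[x,e]+\bar u+\tfrac12[x,\bar u]\pmod{\fm^3}.
\]
Since $I^2\cap\fm^3=\fm I^2$, we may choose the $g_\iota$ so that, modulo $\fm I$, only those attached to $y_{i,a}$ with $0\le a<l$ are non-zero. They equal $\frac12(p,[x_{l-1-a},\ap_i])\in I$. Modulo $\fm^2$, \eqref{vf} gives $D_{i,a}x_{l-1-a}=-[x_l,\omega_i]$ and $D_vx_{l-1}=-[x_l,\lb]$. All roots of height $j$ are real, so $\sum_i[[x,\omega_i],\ap_i]=2x$ on $\g_{-j}$. Therefore, for all $l\ge0$,
\[
q_{p,l}\equiv\Bigl(l-\frac{jk}h\Bigr)(p,x_l)\pmod{I+\fm^2}.
\]
The functions $(p,x_l)$ are coordinates on $\exp(\fa[[t]])$. The coefficient is a unit of $R$, unless $j$ is resonant and $l=m_j$, in which case it is $-js/h$. Filtering further by powers of $\fm$ gives the result.
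\end{proof}

\section{Resonant levels}

By Lemma~\ref{pres}, the generator $K_j$ can act on $M$ only if $E_j$ acts by zero at level $k_0$. We prove this with the help of a second marked point.

\begin{prop}\label{res}
Let $j\ge2$ be resonant, and let $\lb$ be very general of level $k_0$. Then $E_j$ acts by zero on $M$.
\end{prop}
\begin{proof}
Fix a coordinate $H$ of $H_j$, and let $E$ be the same coordinate of $E_j$. Put $m=m_j$. Let $\nu$ be very general of level $h(1-j)/j$. None of the levels of $\lb$, $\nu$, $\lb+\nu$ equals $-h$. Hence $c_\gamma(\lb)\ne0$ and $c_\gamma(\nu)\neq0$ for $\gamma\ne0$, and the numbers $c_\beta(\lb+\nu)$ are pairwise distinct. Put $z=1/\hbar$ and
\[
v=\mu-\frac\lb t-\frac\nu{t-z},\qquad \cT(\mu)=(F_0\otimes M_z)\big/\partial_v\bigl((F_0\otimes M_z)\,dF_0\bigr).
\]
At $\mu=0$ we also use the same quotient twisted by $e^{\chi_z}$, where $\chi_z=z\sum_iy_i(z)=\sum\ep_a/(1-\hbar w_a)$. Call it $\cT'$. Both are $U$-modules.

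1. By \eqref{vf}, the relations and the action of $U$ are polynomial in $\hbar$. They are homogeneous if $\deg\hbar=1$ and $M_z$ is graded by height. At $\hbar=\mu=0$ they are $M_z$-linear. If we put moreover $Y(z)=1$, they become those of $\cM$ in the twisted case, and those of $\cM$ without $\chi$ in the other case. (For the twist, use $d\chi_z=\theta_{e/(1-\hbar t)}$.) By Proposition~\ref{generic} and Nakayama's lemma, $M\otimes M_z$ generates $\cT(\mu)$ over $\C[\hbar,\mu]$ and $\cT'$ over $\C[\hbar]$.

Now fix $z$. For regular $\mu$, \eqref{kk} and Lemma~\ref{loc}(i) give a map $\cT(\mu)\to\cN(v)=M\otimes M_z$. Hence $\cT(\mu)=(M\otimes M_z)[\mu]$. By Lemma~\ref{pois}(iii), $N$ acts on $\cT=\cT(0)$ and commutes with $U$.

2. The algebra $U$ acts on $\cT_\beta$ through symmetric polynomials in the $1/w_a$. So its spectrum consists of configurations in $\mathbb P^1\setminus\{0\}$. We claim that the configurations occurring in $\cT^N$ avoid $z$ and $\infty$. An invariant class is represented by a function $\vp$ of $Y(z)^{-1}Y(0)$. For $g\in(t-z)\C[t^{-1}]$, the form $g\cdot d\vp$ is a combination of forms from $dF_0$. Hence $\sum g(w_a)\Phi_a$, which is a polynomial in the $1/w_a$, kills the class. Suppose there is a cluster $\gamma$ at $z$. Take $g$ bounded at $\infty$, with $g'(z)=1$ and with double zeros at the other finite clusters. The polynomial then has the value $c_\gamma(\nu)\ne0$. Suppose there is a cluster $\gamma$ at $\infty$. Take $g=t+O(1)$, with double zeros at all finite clusters. The value is then $c_\beta(\lb+\nu)-c_{\beta-\gamma}(\lb+\nu)\ne0$. This proves the claim.

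Every non-zero $N$-submodule of $\cT$ contains invariants. So no configuration in the spectrum of $\cT$ contains $z$. The operator $\bar u(z)=\sum\ap_a/(z-w_a)$ is therefore defined on $\cT$. It commutes with $N$, being a value of the rational function whose Taylor series is $\bar u(t)$. Moreover, in a generalised eigenspace of $U$ the invariants occur in one weight only, namely the weight of the finite points. They fill that weight space, since it is the lowest one. Consequently, a weight-preserving operator that commutes with $U$ and $N$ and kills $\cT^N$ is zero.

3. For $\mu=0$ and $u=v+\sum\ap_a/(t-w_a)$, consider the form
\[
t^{-m}(1-\hbar t)^{j-1}H(u)\,dt .
\]
By the choice of the level of $\nu$, its prefactor is $\exp(j\int\kappa)$. At a non-degenerate solution it has no residues at the $w_a$, by gauge invariance. The same holds after a holomorphic perturbation of $v$, with the prefactor changed accordingly. By Lemma~\ref{loc}(i) and Proposition~\ref{van}, the sum of these residues acts by zero on $\cT^N$. The form is $O(t^{-m-2})dt$ at $\infty$. At $z$, the density $H(u)$ has a pole of order at most $j+1$, and only its two leading coefficients contribute to the residue. These are affine-linear in $\bar u(z)$. Let $E^\hbar\in U[\hbar]$ be the residue at $0$. By the residue theorem and Step 2,
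\begin{equation}\label{Eh}
E^\hbar=c_0+(c_1,\bar u(z))\quad\text{on }\cT,\qquad\text{for some }c_0\in\C,\ c_1\in\h .
\end{equation}

4. Call an operator on $M\otimes M_z$ {\it linear\/} if its matrix coefficients with respect to $M_z$ lie in $\pi_\lb(\g)+\C$. We show that $(c_1,\bar u(z))$ is linear. By continuity we may take $\mu$ regular. By Lemma~\ref{loc}(i) we may then compute in $M_0\otimes F_z$, where the operator is $D_g$ with $g=c_1/(z-t)$. Let $\vp\in M$, and let $\psi\in M_z$ be homogeneous. By Lemma~\ref{glin}, $D_g(\vp\otimes\psi)$ equals $\vp\otimes D_g\psi$ up to linear terms. In $F_z$, the degree of $D_g\psi$ exceeds its height by one. By Step 1 of Proposition~\ref{generic}, applied at $z$, we have $D_g\psi=\partial_{-\nu/(t-z)}\omega$ for a form $\omega$ whose degree equals its height. Thus $\omega\in\Omega^1(M_z)$. By Lemma~\ref{glin} and its proof, the relation $\partial_v(\vp\omega)$ equals $\vp\otimes D_g\psi$ up to linear terms. This proves the assertion, and $E^\hbar$ is linear by \eqref{Eh}.

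5. Let $\vp\in M$ be homogeneous. In $\cT'$ write $E^\hbar(\vp e^{\chi_z})=\Psi e^{\chi_z}$, with $\Psi\in(M\otimes M_z)[\hbar]$ homogeneous of degree $\deg\vp+j+m$. By Step 1, $E\vp$ is the value of $\Psi$ at $\hbar=0$, $Y(z)=1$. This is the part of $\Psi|_{Y(z)=1}$ of height $\deg\vp+j+m$. For fixed $z$ the same equation holds in every $\cT_\beta$. By Step 4, that part equals $\pi_\lb(x)\vp$, with $x\in\g_{j+m}$ independent of $\vp$. So $E=\pi_\lb(x)$. By Lemma~\ref{act}, $E$ commutes with $\pi_\lb(e)$ and $\pi_\lb(\fa)$. Since $\pi_\lb$ is faithful on $\n_+$, we get $x\in\s_{j+m}$. As the level is not zero, \eqref{heis} gives $x=0$.
\end{proof}

\section{The complete intersection property}

Put $\cA=\cO\otimes\Sym(\fa_+)$. After inverting $s$, Lemma~\ref{pres} identifies $\cO$ with $R\otimes U/(\tau)$. So $\cA[s^{-1}]$ acts on $\cM[s^{-1}]$, and the vector $1$ is cyclic by Proposition~\ref{cyc}. The Hilbert series of $\cA\otimes\K$ and $M$ agree. Hence $a\mapsto a\cdot1$ is an isomorphism $\cA\otimes\K\to M\otimes\K$. We use it to identify the two spaces.

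\begin{prop}\label{codim1}
{\sf (i)} For each prime $\fp\subset R$ of height one, $M\subset\cA_\fp$.

{\sf (ii)} The operators from $\C[\fc]$ preserve $M\otimes R$, and their values at $\lb_0$ preserve $V_{\lb_0}$.
\end{prop}
\begin{proof}
(i) For $\fp\ne(s)$ this is the cyclicity just noted. Let $\fp=(s)$; then $\cM_\fp=M\otimes R_\fp$. By Proposition~\ref{res}, the operators $E_j$ are divisible by $s$. By Lemma~\ref{pres} and induction on $j$, the $K_j$ preserve $\cM_\fp$. So $\cA_\fp\subset\cM_\fp$. Suppose that equality holds in degrees less than $d$, where $d>0$. Then $(U_+,\fa_+)\cA_\fp$ and $(U_+,\fa_+)\cM_\fp$ agree in degree $d$. The quotient of $(\cM_\fp)_d$ by this submodule has length at most $\nu_d$, by Proposition~\ref{cyc}. The quotient of $(\cA_\fp)_d$ has length at least $\nu_d$, because all the relations in Lemma~\ref{pres} lie in the ideal $(s,U_+)$. Hence equality holds in degree $d$.

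(ii) The only possible poles through $\lb_0$ are $s=0$ and the hyperplanes $c_\gamma=0$. The first has just been excluded, and the others are excluded by Proposition~\ref{regular}. That proposition also shows that each $M^{(i)}$ is preserved at $\lb_0$.
\end{proof}

We now put everything together.

\begin{thm}\label{main}
Let $\g$ be of type $A_r^{(1)}$, $D_r^{(1)}$ or $E_r^{(1)}$, and let $\lb_0$ be a dominant integral weight of positive level.
\begin{itemize}
\item[\sf (i)] The coordinates of the $P_\gamma$ form a regular sequence in $\C[\fc]$.
\item[\sf (ii)] The action of $\C[\fc]$ on $V_{\lb_0}$ factors through $B_{\lb_0}$. It commutes with $\s_j$ for $j\ne-1$, and $(e,X)$ acts as $e$.
\item[\sf (iii)] The map $B_{\lb_0}\otimes\Sym(\fa_+)\to V_{\lb_0}$, $a\mapsto a\cdot1$, is an isomorphism of graded spaces.
\end{itemize}
\end{thm}
\begin{proof}
We prove by induction on $d$ that (iii) holds in degree $d$, and that the first Koszul homology of the $P_\gamma$ vanishes in degree $d$. We use a standard fact about homogeneous elements of positive degree. If their first Koszul homology vanishes in degrees less than $d$, then the same holds for every subsequence, and the higher homology vanishes in degrees at most $d$. (Add the elements one at a time and apply Nakayama's lemma.) By this fact, the induction hypothesis and \eqref{dyn},
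\begin{equation}\label{euler}
\dim(B_{\lb_0}\otimes\Sym\fa_+)_d=\dim(V_{\lb_0})_d+\dim H_1(P_\gamma)_d .
\end{equation}

Take the equations \eqref{oper} at $\lb_0$, and adjoin the variables $x_{l,\gamma}$ with $l=(\lb_0,\gamma)$. The resulting sequence has the same Koszul homology as the $P_\gamma$. So in degrees at most $d$, the closed fibre of the Koszul complex of \eqref{oper} over $R$ has homology only in positions $0$ and $1$. The complex is therefore homotopy equivalent to a two-term complex of free modules. It is a resolution over $\K$, so $\cA_d$ has projective dimension at most $1$. Hence $\cA_d$ has depth at least $2$ at all primes of height at least $3$. At the other primes it is free, by Lemma~\ref{flat}. Thus $\cA_d$ is reflexive, and Proposition~\ref{codim1}(i) gives $M_d\subset\cA_d$.

Specialise at $\lb_0$ and use Proposition~\ref{codim1}(ii). We obtain maps
\[
(\C[\fc]\otimes\Sym\fa_+)_d\longrightarrow(V_{\lb_0})_d\longrightarrow(B_{\lb_0}\otimes\Sym\fa_+)_d ,
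\]
whose composite is the natural projection. So the second map is onto. By \eqref{euler} it is bijective, and $H_1(P_\gamma)_d=0$. Hence the first map is onto, and its kernel is the ideal of the $P_\gamma$ in degree $d$. This completes the induction. The $P_\gamma$ kill the cyclic vector, so they act by zero. The rest of (ii) follows from Lemma~\ref{act} by specialisation.
\end{proof}

In particular, $B_{\lb_0}\otimes\Sym(\fa_+)$ is a maximal commutative algebra of operators on $V_{\lb_0}$. It contains $\s_+=\bigoplus_{j>0}\s_j$, and it is a complete intersection with Hilbert series $\mathcal D_{\lb_0}(q)$. By \cite{LW}, $V_{\lb_0}$ is free over $\Sym(\s_+)$, and the vacuum space of $\s$ is identified with $\Omega_{\lb_0}=V_{\lb_0}/\s_+V_{\lb_0}$.

\begin{cor}
The vacuum space $\Omega_{\lb_0}$ is the complete intersection cut out by the $P_\gamma$ in $\prod_{n\ge1}\q_{-n}$. It is a polynomial ring if no exponent is resonant, for instance in type $A_{n-1}^{(1)}$ with $k_0$ prime to $n$. It is also a polynomial ring in type $A_1^{(1)}$ whenever $(\lb_0,\ap_0)\ne(\lb_0,\ap_1)$.
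\end{cor}
\begin{proof}
By the theorem, $\Omega_{\lb_0}$ is the quotient of $B_{\lb_0}$ by $(e,X)$, which is a non-zero-divisor of degree one. In the cases listed, Steps 1 and 2 of Lemma~\ref{flat} show that the linear forms \eqref{lin} are independent at $\lb_0$. After elimination, the linear part of the equation indexed by $\gamma$ can involve a remaining variable $x_{l,\gamma'}$ only if $\gamma'>\gamma$. Such a variable has degree $(\lb_0+\rho,\gamma')>(\lb_0+\rho,\gamma)$, so it does not occur. Hence the $P_\gamma$ have independent linear parts.
\end{proof}

\begin{ex}
In type $A_1^{(1)}$, the space $\prod\q_{-n}$ has one coordinate $X_n$ in each degree $n\ge1$. Put $a=(\lb_0+\rho,\ap_1)$, and suppose that $2a\ne k_0+2$. There is one equation in each degree $n\equiv0,\pm a\pmod{k_0+2}$, and it eliminates $X_n$. So the monomials in the remaining commuting operators $X_n$, applied to the lowest weight vector, form a basis of the vacuum space. At level $3$ we get
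\[
\Omega_{2\omega_0+\omega_1}=\C[X_n\mid n\equiv\pm1\bmod5],\qquad \Omega_{3\omega_0}=\C[X_n\mid n\equiv\pm2\bmod5].
\]
These bases are indexed by the partitions on the product sides of the two Rogers--Ramanujan identities. For $\lb_0=\rho$, on the other hand, there are two equations of degree $2$. They give $X_2=X_1^2=0$, so the vacuum space is not a polynomial ring.
\end{ex}

\begin{thebibliography}{FKMM}

\bibitem[DS]{DS} {\sc V.G.~Drinfeld, V.V.~Sokolov}. Lie algebras and equations of Korteweg--de Vries type, {\it J. Soviet Math.} {\bf 30}(1985), 1975--2036.

\bibitem[Dy]{Dy} {\sc E.B.~Dynkin}. Some properties of the weight system of a linear representation of a semisimple Lie group, {\it Doklady Akad. Nauk SSSR} {\bf 71}(1950), 221--224.

\bibitem[FF]{FF} {\sc B.~Feigin, E.~Frenkel}. Quantization of soliton systems and Langlands duality, arXiv:0705.2486.

\bibitem[FFR]{FFR} {\sc B.~Feigin, E.~Frenkel, L.~Rybnikov}. Opers with irregular singularity and spectra of the shift of argument subalgebra, {\it Duke Math. J.} {\bf 155}(2010), 337--363; arXiv:0712.1183.

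\bibitem[FS]{FS} {\sc B.~Feigin, A.~Stoyanovsky}. Quasi-particles models for the representations of Lie algebras and geometry of flag manifold, arXiv:hep-th/9308079.

\bibitem[FKMM]{FKMM} {\sc M.~Finkelberg, A.~Kuznetsov, N.~Markarian, I.~Mirkovi\'c}. A note on a symplectic structure on the space of $G$-monopoles, {\it Comm. Math. Phys.} {\bf 201}(1999), 411--421.

\bibitem[Ha]{Ha} {\sc T.~Hausel}. Commutative avatars of representations of semisimple Lie groups, arXiv:2311.02711.

\bibitem[Hu]{Hu} {\sc J.~Huebschmann}. Poisson cohomology and quantization, {\it J. reine angew. Math.} {\bf 408}(1990), 57--113.

\bibitem[Ka1]{Ka1} {\sc V.G.~Kac}. ``Infinite dimensional Lie algebras'', third edition, Cambridge Univ. Press, 1990.

\bibitem[Ka2]{Ka2} {\sc V.G.~Kac}. Laplace operators of infinite-dimensional Lie algebras and theta functions, {\it Proc. Nat. Acad. Sci. USA} {\bf 81}(1984), 645--647.

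\bibitem[Ki]{Ki} {\sc A.A.~Kirillov}. Introduction to family algebras, {\it Moscow Math. J.} {\bf 1}(2001), 49--64.

\bibitem[Ko]{Ko} {\sc B.~Kostant}. The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group, {\it Amer. J. Math.} {\bf 81}(1959), 973--1032.

\bibitem[LVY]{LVY} {\sc S.~Lacroix, B.~Vicedo, C.~Young}. Affine Gaudin models and hypergeometric functions on affine opers, {\it Adv. Math.} {\bf 350}(2019), 486--546; arXiv:1804.01480.

\bibitem[LW]{LW} {\sc J.~Lepowsky, R.L.~Wilson}. The structure of standard modules, I: Universal algebras and the Rogers--Ramanujan identities, {\it Invent. Math.} {\bf 77}(1984), 199--290.

\bibitem[MTV]{MTV} {\sc E.~Mukhin, V.~Tarasov, A.~Varchenko}. Bethe algebra of the $\mathfrak{gl}_{N+1}$ Gaudin model and algebra of functions on the critical set of the master function, arXiv:0910.4690.

\bibitem[MV1]{MV1} {\sc E.~Mukhin, A.~Varchenko}. Critical points of master functions and flag varieties, {\it Commun. Contemp. Math.} {\bf 6}(2004), 111--163.

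\bibitem[MV2]{MV2} {\sc E.~Mukhin, A.~Varchenko}. Quasi-polynomials and the Bethe Ansatz, arXiv:math/0604048.

\bibitem[Pa]{Pa} {\sc D.I.~Panyushev}. Weight multiplicity free representations, $\g$-endomorphism algebras, and Dynkin polynomials, {\it J. London Math. Soc.} {\bf 69}(2004), 273--290.

\bibitem[SV]{SV} {\sc V.~Schechtman, A.~Varchenko}. Arrangements of hyperplanes and Lie algebra homology, {\it Invent. Math.} {\bf 106}(1991), 139--194.

\end{thebibliography}
\end{document}
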